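\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Volr}{\Vol_R}
\newcommand{\Per}{\mathrm{Per}}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title[A sharp lower bound for the renormalized volume]{A sharp lower bound for the renormalized volume of convex co-compact hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the renormalized volume of a convex co-compact hyperbolic $3$-manifold is the maximum, over all compact cores, convex or not, of an explicit function of the volume, the boundary area and the boundary mean curvature. In particular, it exceeds the volume of every core with minimal boundary, unless that boundary is totally geodesic.
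\end{abstract}
\maketitle

\section{Introduction}

The renormalized volume $\Volr(X)$ of a convex co-compact hyperbolic $3$-manifold $X$ is what remains of its infinite volume after the divergent terms are subtracted along a foliation of the ends. It goes back to Henningson--Skenderis~\cite{HS} and Krasnov~\cite{Kr}, and Takhtajan--Teo~\cite{TT} related it to the Liouville action. We normalize it as in Krasnov--Schlenker~\cite{KS}, so that it vanishes on Fuchsian manifolds. These authors showed that among the metrics at infinity of given area, the one of constant curvature gives the largest volume. Seen from inside $X$, this means that a compact \emph{convex} domain $N$, with boundary components $S_j$ of genus $g_j$ and mean curvature $H$, satisfies
\begin{equation}\label{intro}
\Volr(X)\geq \Vol(N)-\tfrac14\int_{\partial N}H-\sum_j\pi(g_j-1)\log\left(\frac{|S_j|+\frac12\int_{S_j}H}{2\pi(g_j-1)}-1\right).
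\end{equation}

Ciobotaru--Moroianu~\cite{CM} applied the same principle to the minimal surface of an almost-Fuchsian manifold, and deduced that $\Volr\geq0$ on such manifolds, with equality only in the Fuchsian case. Their argument needs the normal geodesics of the surface to foliate the ends. Positivity for all quasi-Fuchsian manifolds was later reached by deforming the metric: Bridgeman--Brock--Bromberg~\cite{BBB} and Vargas Pallete~\cite{VP} identified the infimum of $\Volr$ when the boundary is incompressible. Mazzoli~\cite{Maz} did the same for the dual volume, and Bridgeman--Brock--Bromberg~\cite{BBB2} bounded $\Volr$ from below in terms of the Weil--Petersson distance. For compressible boundary $\Volr$ may be negative, and lower bounds were given by Bridgeman--Canary~\cite{BC}.

The link with minimal surfaces was taken up by Vargas Pallete--Viana~\cite{VPV}, who read $\Volr$ off the isoperimetric profile. Their comparison theorem for this profile assumes that $\Volr(X)$ exceeds the volume of the region $\Omega_0$ enclosed by the outermost minimal surfaces, and they ask for which manifolds this is true. For Weil--Petersson curves, Martino~\cite{Mar} recently compared the renormalized volume with the renormalized area of minimal surfaces.

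In this note we remove every curvature assumption from \eqref{intro}. We prove that it holds for \emph{every} compact core $N$ of \emph{every} convex co-compact manifold, once $H$ is replaced by its positive part, and we find all the cases of equality. Equality occurs in each manifold, so we obtain a variational formula for $\Volr(X)$ (Corollary~\ref{cor:max}). It follows from a stronger inequality for a single end, Theorem~\ref{thm:main}. If $\partial N$ is minimal, with principal curvatures $\pm\lambda$, we get
\begin{equation}\label{intro2}
\Volr(X)\geq\Vol(N)+\tfrac12\int_{\partial N}\lambda^2 .
\end{equation}
The coefficients in \eqref{intro2} are optimal. This inequality strengthens the positivity theorem for all quasi-Fuchsian manifolds, with a proof that stays inside one manifold. It also answers the question of Vargas Pallete--Viana in their setting of quasi-Fuchsian and acylindrical manifolds: $\Volr(X)>\Vol(\Omega_0)$ unless $\partial\Omega_0$ is totally geodesic. For Schottky manifolds we obtain a lower bound in terms of the length of a graph, with optimal leading coefficient. Manifolds with cusps are not treated.

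The equidistant surfaces of $\partial N$ may become singular, so we use them only as moving obstacles for a problem of prescribed mean curvature. For a suitable choice of that curvature, the minimum is a concave function after a change of variables. Testing a minimizer against its parallel surfaces is an idea of Bavard--Pansu~\cite{BP} and Bray~\cite{Bray}. It is used in \cite{VPV}, and our first step is a variant of the minimizing hull of Huisken--Ilmanen~\cite{HI}. Brendle--Chodosh~\cite{BrCh} proved a Penrose-type inequality for a renormalized volume in genus zero. The genus zero counterpart of \eqref{intro} is the Minkowski inequality in $\bH^3$ of Nat\'ario~\cite{Nat}, see also \cite{VPV}; it was recently extended to non-convex surfaces in \cite{Mink}.

\section{Convex co-compact hyperbolic $3$-manifolds}

Throughout, $X$ is a connected, oriented, convex co-compact hyperbolic $3$-manifold of infinite volume. It is the interior of a compact manifold, and each end is bounded at infinity by a closed Riemann surface $\Sigma$. We assume that these surfaces have genus at least $2$. When an end of genus $g$ has been chosen, we write
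\[P:=-\pi\chi(\Sigma)=2\pi(g-1).\]

Let $Y\subset X$ be a closed co-oriented surface, with shape operator $A$, principal curvatures $k_1,k_2$ and mean curvature $H=k_1+k_2$. Our sign makes $H$ positive on convex domains for the outer normal. The Gaussian curvature is $\kappa=k_1k_2-1$. The parallel surface $Y_s$ at signed distance $s$ has area form
\begin{equation}\label{par}
dY_s=(\cosh s+k_1\sinh s)(\cosh s+k_2\sinh s)\,dY ,
\end{equation}
and the form $\kappa\,dY_s$ does not depend on $s$. With $P_Y:=-\pi\chi(Y)$, the Gauss--Bonnet formula gives, for small $|s|$,
\begin{equation}\label{steiner}
|Y_s|=P_Y+(|Y|-P_Y)\cosh 2s+\tfrac12\sinh 2s\int_YH .
\end{equation}
Formula \eqref{steiner} remains valid when $Y$ is embedded and only $C^{1,1}$. Indeed, the normal map is then bi-Lipschitz for small $|s|$, \eqref{par} holds almost everywhere, and Gauss--Bonnet follows by smoothing in $W^{2,2}$.

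\subsection{Collars and cores}

\begin{definition}
A \emph{collar} of an end of genus $g$ is a closed connected domain $E\subset X$ which contains this end and no other, and whose boundary $S$ is smooth, compact and connected. We co-orient $S$ towards $E$. The collar is \emph{taut} if every closed oriented surface embedded in $E$ and homologous in $E$ to $S$ has a component of genus at least $g$.

A \emph{core} is a compact domain $N$ such that the closure of $X\setminus N$ is a disjoint union of taut collars, one for each end.
\end{definition}

Tautness is a purely topological condition. By the next lemma, it holds for the usual compact cores, whose complement is a product, and for every collar in a quasi-Fuchsian manifold.

\begin{lemma}\label{lem:taut}
A collar $E$ is taut in each of the following cases:
\begin{enumerate}
\item $E$ lies in a product neighborhood $\bR\times\Sigma$ of the end;
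\item $X$ is a handlebody and $H_1(X\setminus E)\to H_1(X)$ is onto.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y\subset E$ be homologous to $S$. In the first case $Y$ projects to $\Sigma$ with degree $\pm1$. Some component has non-zero degree, hence genus at least $g$.

In the second case, push $Y$ off $S$ and embed $X$ in the $3$-sphere. Some component $Y_0$ has odd intersection number with a proper ray in $E$ starting on $S$. It therefore bounds a compact domain $D$ with $X\setminus E\subset D\subset X$. The genus of $Y_0$ is $b_1(D)\geq b_1(X)=g$.
\end{proof}

\subsection{Funnel ends}

A collar $E$ is a \emph{funnel} if $k_1,k_2>-1$ on $S$ and the normal exponential map $[0,\infty)\times S\to E$ is a diffeomorphism. In that case the induced metrics $g_s$ on the surfaces $S_s$ define a \emph{metric at infinity}
\[h_S:=\lim_{s\to\infty}e^{-2s}g_s=\tfrac14g_0((1+A)^2\cdot,\cdot)\]
in the conformal class of $\Sigma$. Its area form and curvature are
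\begin{equation}\label{hS}
dh_S=\tfrac14(1+k_1)(1+k_2)\,dS,\qquad \kappa_{h_S}=\frac{4(k_1k_2-1)}{(1+k_1)(1+k_2)} .
\end{equation}
Every metric in this conformal class arises from an equidistant foliation, which is unique near infinity; see \cite{KS}. For $c>0$ and $a:=c/(1+c)$ we shall use the identity
\begin{equation}\label{wein}
k_1k_2-1+c(1+k_1)(1+k_2)=(1+c)\left[(k_1+a)(k_2+a)-(1-a)^2\right].
\end{equation}
A funnel has $\kappa_{h_S}=-4c$ exactly when this expression vanishes on $S$.

\section{The renormalized volume}

Let $E$ be a collar, and let $h_\cF$ be the conformal metric of curvature $-4$ on $\Sigma$. Its area is $P/2$. Denote by $\Sigma_r$, for $r\geq r_0>0$, the leaves of the corresponding foliation, with $r_0$ so large that they lie in the interior of $E$. Let $E_r$ be the compact part of $E$ between $S$ and $\Sigma_r$. By \eqref{par}, the volume form on $[r_0,\infty)\times\Sigma$ is $J\,dr\,dh_\cF$, where
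\[J(r,x)=e^{2r}+2+j(x)e^{-2r}\]
for some smooth function $j$. The mean curvature $\partial_r\log J$ of $\Sigma_r$ tends uniformly to $2$.

\begin{definition}
The renormalized volume of the collar $E$ is
\[\Volr(E):=\Vol(E_r)-\tfrac14\int_{\Sigma_r}H-Pr .\]
\end{definition}

The expression of $J$ shows that this is independent of $r$, and that
\begin{equation}\label{volEr}
\Vol(E_r)=\Volr(E)+\int_\Sigma\left(\tfrac12e^{2r}+2r-\tfrac12je^{-2r}\right)dh_\cF .
\end{equation}
If $N$ is a core with collars $E_j$, the renormalized volume of \cite{KS,CM} is
\begin{equation}\label{sum}
\Volr(X)=\Vol(N)+\sum_j\Volr(E_j).
\end{equation}
The same holds with $\Vol(N)=0$ if $X$ is cut into two collars by a single surface.

For $\Omega\subset X$ we put $V(\Omega):=\Vol(\Omega\cap E)$. The renormalized volume enters our argument through the following estimate, which is close in spirit to \cite[Theorem~1.2]{VPV}.

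\begin{lemma}\label{lem:infty}
There exists $C>0$ with the following property. Let $0<\tau<1$ and $r\geq r_0$. Let $\Omega$ be a closed domain with $C^1$ boundary which contains $(X\setminus E)\cup E_r$ and meets $E$ in a compact set. Then
\[|\partial\Omega|-2\tau V(\Omega)\geq 2P-P\log\frac{2}{1-\tau}-2\tau\Volr(E)-Ce^{-2r}.\]
\end{lemma}
\begin{proof}
For $x\in\Sigma$ let $b(x)\geq r$ be the largest number such that $(b(x),x)\in\Omega$. These points lie on $\partial\Omega$. The $2$-form $J\,dh_\cF$ has norm $1$, so the area formula gives $|\partial\Omega|\geq\int_\Sigma J(b(x),x)\,dh_\cF$. Moreover, $\Omega$ lies below the graph of $b$, so \eqref{volEr} yields
\[V(\Omega)\leq\Volr(E)+\int_\Sigma\left(\tfrac12e^{2b}+2b-\tfrac12je^{-2b}\right)dh_\cF .\]
Since $b\geq r>0$, we obtain
\[|\partial\Omega|-2\tau V(\Omega)\geq\int_\Sigma\left((1-\tau)e^{2b}+2-4b\right)dh_\cF-2\tau\Volr(E)-Ce^{-2r}.\]
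The minimum of the integrand over $b\in\bR$ is $4-2\log\frac2{1-\tau}$.
\end{proof}

\section{Proof of the main result}

We write $f_+:=\max(f,0)$.

\begin{theorem}\label{thm:main}
Let $E$ be a taut collar of an end of genus $g\geq2$, with boundary $S$. For every $c>0$,
\begin{equation}\label{main}
\Volr(E)+\tfrac14\int_S\big((1+c)H+2c\big)_+\;\geq\;\pi(g-1)(1+c+\log c).
\end{equation}
Equality holds if and only if $E$ is a funnel whose metric at infinity has constant curvature $-4c$.
\end{theorem}

Some topological hypothesis is needed: \eqref{main} fails for large $c$ if $E$ is the exterior of a sufficiently small ball in a handlebody.

\subsection{An obstacle problem}

Fix $c>0$ and set $m:=1+2c+2c^2$. For $t\geq0$ define
\[d(t):=e^{2t}+2c+me^{-2t},\qquad n(t):=e^{2t}-me^{-2t},\qquad \tau(t):=\frac{n(t)}{d(t)} ,\]
and $c_t:=ce^{-2t}$. Then $|\tau|<1$, and direct computation gives
\begin{gather}
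\tau(t)+\frac{c_t}{1+c_t}=\frac{(e^{2t}-1)(e^{2t}+1+2c)}{d(t)(e^{2t}+c)},\label{tau1}\\
1-\tau(t)=2ce^{-2t}(1+o(1))\quad\text{as }t\to\infty.\label{tau2}
\end{gather}
In particular $\tau(0)=-c/(1+c)$.

Let $K_0$ be the closure of $X\setminus E$, and let $K_t$ be its closed $t$-neighborhood. These sets are connected. A set $\Omega$ of finite perimeter is \emph{admissible at time $t$} if it contains $K_t$ up to a null set and $\Omega\cap E$ is bounded. Define
\[F(t):=\inf\big\{\Per(\Omega)-2\tau(t)V(\Omega)\ :\ \Omega\text{ admissible at time }t\big\}.\]

\begin{lemma}\label{lem:min}
The infimum is attained for every $t\geq0$, and $F$ is lower semi-continuous. Up to a null set, every minimizer $\Omega$ is a closed domain with compact embedded $C^{1,1}$ boundary. This boundary is smooth with $H=2\tau(t)$ outside $K_t$, and it satisfies $P_{\partial\Omega}\geq P$.
\end{lemma}
\begin{proof}
Choose $r$ such that $K_t\cap E\subset E_r$ and such that the leaves beyond $\Sigma_r$ have mean curvature larger than $2\tau$. Apply the divergence theorem to $\partial_r$ on the part of $\Omega$ beyond $\Sigma_r$. It shows that removing this part lowers the functional, unless the part is null. So we may minimize among subsets of $K_0\cup E_r$, where minimizers exist by compactness. The same $r$ works for nearby times. If $t_k\to t$, minimizers at the times $t_k$ thus subconverge in $L^1$ to a set admissible at time $t$, which proves the semi-continuity.

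For the regularity we use an argument in the manner of Barozzi--Massari~\cite{BM}. The obstacle $K_t$ is a union of closed embedded balls of some fixed radius $\rho>0$. Such a ball $B$ carries a vector field of length at most $1$, equal to the outer normal on $\partial B$, whose divergence is bounded by a constant $\Lambda=\Lambda(\rho)$. The divergence theorem on $B\setminus\Omega'$ gives
\[\Per(\Omega'\cup B)\leq\Per(\Omega')+\Lambda\Vol(B\setminus\Omega')\]
for every set $\Omega'$ of finite perimeter. Countably many of these balls cover $K_t$ up to a null set. Adding them one at a time, we get the same inequality with $K_t$ in place of $B$. If the symmetric difference $\Omega'\triangle\Omega$ is bounded, then $\Omega'\cup K_t$ is admissible, and therefore
\[\Per(\Omega)\leq\Per(\Omega')+(\Lambda+2)\Vol(\Omega'\triangle\Omega).\]
In dimension $3$, a set with this property has an embedded boundary of class $C^{1,\theta}$ for some $\theta>0$ (Tamanini~\cite{Tam}). Its mean curvature is bounded, so it is locally the graph of a function $u$ lying in $W^{2,p}$ for all $p<\infty$. Outside $K_t$ there is no constraint, so there the boundary is smooth with $H=2\tau$.

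Consider a contact point with $K_t$, lying over $x_0$. There the graph is touched from inside $\Omega$ by a ball of radius $\rho$. Let $L$ be the affine function tangent to $u$ at $x_0$. Then $w=u-L+C|x-x_0|^2$ is non-negative near $x_0$, vanishes at $x_0$, and solves a uniformly elliptic equation with bounded right-hand side. The Harnack inequality gives $|u-L|\leq C'|x-x_0|^2$, uniformly in $x_0$. Interior Schauder estimates on balls which avoid the contact set then bound $D^2u$ on those balls. Hence $u\in C^{1,1}$.

It remains to bound the Euler characteristic. Suppose that a component $Y$ of $\partial\Omega$ is a sphere. It bounds a ball $B$ which lifts to $\bH^3$. The gradient of a Busemann function has divergence $2$, so
\[|Y|\geq2\Vol(B)>2|\tau|\Vol(B).\]
If $\Omega$ lies on the outer side of $Y$, then $\Omega\cup B$ is a better competitor. If $\Omega$ lies on the inner side, the connected set $K_t$ is either disjoint from $B$ or contained in it. In the first case $\Omega\setminus B$ is a better competitor. In the second case $Y$ is homologous to $S$ in $E$, contrary to tautness. So no component of $\partial\Omega$ is a sphere. By tautness one of them has genus at least $g$, and thus $\chi(\partial\Omega)\leq2-2g$.
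\end{proof}

\subsection{Concavity}

Set $y:=1+ce^{-2t}$ and $z:=n/y$. Since $z'=2d/y^2>0$, the function $z$ is a coordinate which maps $[0,\infty)$ onto a half-line $[z_0,\infty)$. Define $G$ on this half-line by
\[G(z(t)):=\frac{d(t)\big(F(t)-P\big)+2Pt\,n(t)}{y(t)} .\]
Let $\Omega$ be a minimizer at time $t_0$. There are unique numbers $\alpha,\beta,v$ for which the functions
\[\cA(t)=P+\alpha e^{2t}+\beta e^{-2t},\qquad \cV(t)=v+Pt+\tfrac12\left(\alpha e^{2t}-\beta e^{-2t}\right)\]
satisfy $\cA(t_0)=|\partial\Omega|$, $\cA'(t_0)=\int_{\partial\Omega}H$ and $\cV(t_0)=V(\Omega)$. Note that $\cV'=\cA$. Put
\[\ell_\Omega(z):=2(c\alpha-v)z+2(m\alpha+\beta).\]

\begin{lemma}\label{lem:concave}
The function $G$ is concave. It lies below the affine function $\ell_\Omega$, and touches it at $z(t_0)$.
\end{lemma}
\begin{proof}
Let $\Omega_s$ be the domain bounded by the parallel surface $(\partial\Omega)_s$. For small $|s|$ with $t_0+s\geq0$, it is admissible at time $t_0+s$. This is clear for $s\geq0$. For $s<0$, the ball of radius $|s|$ around a point of $K_{t_0+s}$ lies in $K_{t_0}\subset\Omega$, so that point belongs to $\Omega_s$.

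Write $t=t_0+s$ and $\delta:=P_{\partial\Omega}-P\geq0$. By \eqref{steiner} we have $|\partial\Omega_s|=\cA(t)-2\delta\sinh^2s$, and $V(\Omega_s)$ is obtained by integrating in $s$. Hence
\begin{equation}\label{comp}
\begin{aligned}
F(t)&\leq|\partial\Omega_s|-2\tau V(\Omega_s)\\
&=\cA(t)-2\tau\cV(t)-2\delta\left(\sinh^2s-2\tau\int_0^s\sinh^2\sigma\,d\sigma\right).
\end{aligned}
\end{equation}
The last bracket is positive for small $s\neq0$. So $F\leq\cA-2\tau\cV$ near $t_0$, with equality at $t_0$. Next, using $ce^{2t}+m=cn+my$, we compute
\begin{align*}
d(\cA-2\tau\cV-P)+2Ptn&=-2vn+\alpha e^{2t}(d-n)+\beta e^{-2t}(d+n)\\
&=-2vn+2\alpha(ce^{2t}+m)+2\beta y\\
&=y\,\ell_\Omega(z).
\end{align*}
Thus $G\leq\ell_\Omega$ near $z(t_0)$, with equality at that point.

Suppose that $G$ dips below one of its chords. By semi-continuity, the difference between $G$ and the chord attains a negative minimum, on a closed set which avoids the endpoints. At a point of this set, the affine function touching $G$ from above must be parallel to the chord. The set is therefore also open, which is absurd. So $G$ is concave, and the local inequality $G\leq\ell_\Omega$ holds globally.
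\end{proof}

\subsection{The inequality}

We compare the slopes of $G$ at the two ends of its domain. For large $t$ the obstacle $K_t$ contains $E_{t-C}$, for some constant $C$. Lemma~\ref{lem:infty} and \eqref{tau2} give
\[F(t)\geq2P-2Pt+P\log c-2\Volr(E)-o(1).\]
Since $G/z=(F-P)/\tau+2Pt$ and $t(1-\tau)\to0$, it follows that
\begin{equation}\label{slopeinf}
\liminf_{z\to\infty}G(z)/z\geq P(1+\log c)-2\Volr(E).
\end{equation}

Now let $\Omega$ be a minimizer at time $0$. Its parameters are
\[\alpha=\tfrac12(|\partial\Omega|-P)+\tfrac14\int_{\partial\Omega}H,\qquad v=V(\Omega)-\tfrac14\int_{\partial\Omega}H .\]
By Lemma~\ref{lem:concave}, the left-hand side of \eqref{slopeinf} is at most $2(c\alpha-v)$. This reads
\begin{equation}\label{hull}
\Volr(E)+\tfrac14\int_{\partial\Omega}\big((1+c)H+2c\big)\geq\tfrac P2(1+c+\log c)+V(\Omega).
\end{equation}
On $\partial\Omega\setminus S$ we have $H=2\tau(0)=-2c/(1+c)$, so the integrand vanishes. On $\partial\Omega\cap S$ the mean curvatures of $\partial\Omega$ and $S$ agree almost everywhere, as they do for any two $W^{2,p}$ graphs on their coincidence set. The integral in \eqref{hull} is therefore at most the one in \eqref{main}. Since $V(\Omega)\geq0$, inequality \eqref{main} is proved.

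\subsection{The equality case}

For a collar $E$ with boundary $S$, set
\[\cD_c(E):=\Volr(E)+\tfrac14\int_S\big((1+c)H+2c\big)-\tfrac P2(1+c+\log c).\]

Assume first that $E$ is a funnel with $\kappa_{h_S}=-4c$. By \eqref{wein}, $(k_1+a)(k_2+a)=(1-a)^2$. As $k_i>-1$, the two factors cannot both be negative. They are therefore positive, and the positive part in \eqref{main} can be dropped. We have $h_\cF=c\,h_S$, so $S_s=\Sigma_r$ with $r=s-\frac12\log c$, and \eqref{steiner} gives
\[\Volr(E)=-\tfrac14\int_SH+\tfrac P2\log c .\]
Computing the area of $h_S$ from \eqref{hS} and from Gauss--Bonnet, we find $c\,(|S|+\frac12\int_SH-P)=P$. Together these identities say that $\cD_c(E)=0$, so equality holds.

Conversely, assume equality in \eqref{main}. Then $V(\Omega)=0$ in \eqref{hull}, so $\Omega=K_0$, and $\cD_c(E)=0$. By \eqref{slopeinf}, the asymptotic slope of the concave function $G$ equals the slope of $\ell_{K_0}$. Hence $G=\ell_{K_0}$, which means that
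\begin{equation}\label{rigid}
F(t)=\cA(t)-2\tau(t)\cV(t)\qquad\text{for all }t\geq0,
\end{equation}
where $\cA,\cV$ are the functions attached to $K_0$. Comparing with \eqref{comp}, we see that $P_S=P$. Let $t_1\in(0,\infty]$ be the normal injectivity radius of $S$ in $E$. For $t<t_1$, the domain $K_t$ has smooth boundary $S_t$ of area $\cA(t)$, and $V(K_t)=\cV(t)$. By \eqref{rigid} it is a minimizer.

Fix $t\in(0,t_1)$, and let $E'\subset E$ be the collar bounded by $S_t$. Outward variations of $K_t$ are admissible, so $H\geq2\tau(t)$ on $S_t$. By \eqref{tau1} we get $(1+c_t)H+2c_t>0$ there. Also,
\begin{align*}
\cD_{c_t}(E')&=\Volr(E)-\cV(t)+\tfrac14(1+c_t)\cA'(t)+\tfrac12c_t\cA(t)-\tfrac P2(1+c_t+\log c_t)\\
&=\Volr(E)+c\alpha-v-\tfrac P2(1+\log c)=\cD_c(E)=0 .
\end{align*}
Smooth perturbations of $E'$ are taut, so \eqref{main} shows that $E'$ is a local minimum of $\cD_{c_t}$. Under a normal variation of speed $f$, the quantities $\Volr(E')$, $|S_t|$ and $\int H$ vary by $-\int f$, $\int fH$ and $2\int f(k_1k_2+1)$ respectively. Hence
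\[k_1k_2-1+c_t(1+k_1)(1+k_2)=0\qquad\text{on }S_t .\]
Combined with \eqref{wein} and $(1+c_t)H+2c_t>0$, this gives $k_i>-c_t/(1+c_t)>-1$ on $S_t$. Principal curvatures evolve by $k'=1-k^2$ along the normal flow. So $k_i>-1$ on $S$ as well, and $S$ has no focal points in the direction of its normal.

Suppose that $t_1<\infty$. In the absence of focal points, two sheets of the immersed surface $S_{t_1}$ must touch at some point $x$, with opposite normals. Add to $K_{t_1}$ the ball of radius $\varepsilon$ centered at $x$. The resulting admissible set has perimeter at most $\cA(t_1)-2\pi\varepsilon^2+o(\varepsilon^2)$ and volume $\cV(t_1)+O(\varepsilon^3)$, contradicting \eqref{rigid}. Thus $t_1=\infty$ and $E$ is a funnel. By \eqref{hS} the metric $h_{S_t}=e^{2t}h_S$ has curvature $-4c_t$, so $h_S$ has curvature $-4c$. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Lower bounds for the renormalized volume}

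\begin{corollary}\label{cor:max}
For every convex co-compact manifold $X$ whose ends have genus $g_j\geq2$, the renormalized volume $\Volr(X)$ is the maximum of
\[\Vol(N)-\tfrac14\int_{\partial N}H_+-\sum_j\pi(g_j-1)\log\left(\frac{|S_j|+\frac12\int_{S_j}H_+}{2\pi(g_j-1)}-1\right)\]
over all cores $N$, with boundary components $S_j$. The arguments of the logarithms are always positive. The maximum is attained exactly when $H\geq0$ and each $S_j$ bounds a funnel with constant curvature at infinity.
\end{corollary}
\begin{proof}
For a taut collar, put $Q:=|S|+\frac12\int_SH_+-P$. Since $((1+c)H+2c)_+\leq(1+c)H_++2c$, with equality only where $H\geq0$, Theorem~\ref{thm:main} gives
\[\Volr(E)\geq-\tfrac14\int_SH_+-\tfrac c2Q+\tfrac P2(1+\log c)\qquad\text{for all }c>0 .\]
Letting $c\to\infty$ shows that $Q>0$. The best choice is $c=P/Q$, and it yields
\begin{equation}\label{logform}
\Volr(E)\geq-\tfrac14\int_SH_+-\tfrac P2\log\frac QP .
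\end{equation}
Equality holds exactly when $H\geq0$ and $E$ is a funnel with constant curvature at infinity. This is the case for $S=\Sigma_r$ with $r$ large. We conclude by \eqref{sum}.
\end{proof}

In the next statement we allow $N$ to be a single surface in a quasi-Fuchsian manifold, counted twice in $\partial N$.

\begin{corollary}\label{cor:min}
Let $N$ be a core with product collars and minimal boundary. Let $\pm\lambda$ be the principal curvatures, and let $\mu_j$ be the average of $\lambda^2$ over $S_j$. Then $\mu_j<1$ and
\[\Volr(X)\geq\Vol(N)+\sum_j2\pi(g_j-1)\artanh\mu_j\geq\Vol(N)+\tfrac12\int_{\partial N}\lambda^2 .\]
Both inequalities are strict unless $\partial N$ is totally geodesic, in which case $\Volr(X)=\Vol(N)$.
\end{corollary}
\begin{proof}
We drop the index $j$. By Gauss--Bonnet, $2P=(1+\mu)|S|$, so $2Q=(1-\mu)|S|$ and $\mu<1$. Inequality \eqref{logform} becomes
\[\Volr(E)\geq P\artanh\mu\geq\tfrac12\mu|S| ,\]
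and the second step is strict if $\mu>0$. Equality in the first step forces $\lambda$ to be constant, by \eqref{hS}. The Hopf differential of $S$ has zeros, so $\lambda=0$. Conversely, a product collar with totally geodesic boundary is half of a Fuchsian manifold, and then $\Volr(E)=0$.
\end{proof}

This applies to the outermost region $\Omega_0$ of \cite{VPV}. Moreover, every quasi-Fuchsian manifold contains an embedded minimal surface $S$ isotopic to the fiber, by Freedman--Hass--Scott~\cite{FHS}. So for all quasi-Fuchsian manifolds of genus $g$,
\begin{equation}\label{qf}
\Volr(X)\geq4\pi(g-1)\artanh\left(\frac1{|S|}\int_S\lambda^2\right)\geq\int_S\lambda^2\geq0 ,
\end{equation}
and $\Volr(X)=0$ only if $X$ is Fuchsian.

\begin{remark}
The coefficient of $\Vol(N)$ in \eqref{intro2} is optimal because of the totally geodesic case. To see that the other one is optimal too, let $X$ be almost-Fuchsian. Then $S$ bounds two funnels, and the volume renormalized with their metrics at infinity $h^\pm$ is zero \cite{CM}. Write $h_\cF=e^{2\omega_\pm}h^\pm$. The conformal change formula of Guillarmou--Moroianu--Schlenker~\cite{GMS} and \eqref{hS} give
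\[\Volr(X)=-\tfrac14\sum_\pm\int_S\left(|d\omega_\pm|^2+2\kappa_{h^\pm}\omega_\pm\right)dh^\pm\leq\sum_\pm\int_Sp\,\omega_\pm\,dS,\]
where $p:=\frac12(1+\lambda^2)$. With $q:=\frac12(1-\lambda^2)$ we have $\int_Sqe^{2\omega_\pm}=P=\int_Sp$. Integrating the elementary inequality $2p\,\omega\leq p\log(p/q)+qe^{2\omega}-p$, we get
\[\Volr(X)\leq\int_S(1+\lambda^2)\artanh(\lambda^2).\]
Hence $\Volr(X)/\int_S\lambda^2$ tends to $1$ as $\max\lambda\to0$.
\end{remark}

Finally, we turn to handlebodies, where positivity fails.

\begin{corollary}
Let $X$ be a Schottky manifold of genus $g\geq2$. Let $\Theta\subset X$ be a finite connected embedded graph with geodesic edges and total length $L$, such that $H_1(\Theta)\to H_1(X)$ is onto. Then $L>2g-2$ and
\[\Volr(X)\geq-\frac\pi2L-\pi(g-1)\log\left(\frac L{2g-2}-1\right).\]
\end{corollary}
\begin{proof}
Let $N_\varepsilon$ be the union of the tubes of radius $\varepsilon$ around the edges, smoothed at scale $\varepsilon$ near the vertices. It is a core by Lemma~\ref{lem:taut}. Its volume and boundary area tend to $0$ with $\varepsilon$. Each vertex contributes $O(\varepsilon)$ to $\int H_+$, and the tubes contribute $2\pi L+o(1)$. Apply Corollary~\ref{cor:max} and let $\varepsilon\to0$. The inequality $L>2g-2$ is strict because $\Volr(X)$ is finite.
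\end{proof}

\begin{remark}
The coefficient $\pi/2$ cannot be lowered. Take the group generated by $g$ translations of large length $s$ along fixed coplanar axes through one point. The axes project to a graph of length $L=gs$. The convex core is a totally geodesic surface whose boundary has length $2L-O(1)$ and bending angle $\pi$. By \cite[Theorem~3.7]{BBB}, $\Volr(X)$ is at most the volume of the convex core minus one quarter of the length of the bending lamination. Here this gives $\Volr(X)\leq-\frac\pi2L+O(1)$.
\end{remark}

\end{document}
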